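# Distinguishing all graphs with Frege proofs of quasipolynomial size

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that any two non-isomorphic graphs on $n$ vertices have a Frege proof of non-isomorphism of size $2^{(\log n)^{O(1)}}$. To our knowledge, no subexponential bound for arbitrary graphs had been established in any standard propositional proof system, including extended Frege. The starting point is Pago's method of lifting a hypothetical isomorphism to pairs and contracted sets inside a proof. We combine it with formulas for membership in permutation groups whose closure properties have short proofs, and with Babai's local certificates. A short argument about definable set families takes the place of Babai's Split-or-Johnson routine.

## 1 Introduction and results

Graph isomorphism has become a standard test case for propositional and algebraic proof systems. For two graphs $\mathcal G,\mathcal H$, one writes down a formula $\mathrm{ISO}(\mathcal G,\mathcal H)$ (Definition 8), or a polynomial system, whose solutions are the isomorphisms. The question is how hard it is to refute when there are none. Most known answers are negative. Resolution needs exponential size [18], even with the global symmetry rule [19]. The polynomial calculus and sum-of-squares need linear degree [3, 13].

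Short refutations are known for particular graphs. Schweitzer and Seebach [17] found them for Cai–Fürer–Immerman graphs and multipedes in resolution with symmetry rules, and they note that the general case is open for those systems. Pago [15] gave polynomial-size refutations in the extended polynomial calculus for all graphs distinguished by Choiceless Polynomial Time, a logic that has since been shown not to capture polynomial time [14]. Dawar, Grädel, Kullmann and Pago [7] carried his result over to the symmetric Ideal Proof System.

This leaves a basic question: does some standard proof system have subexponential refutations for *all* pairs of non-isomorphic graphs? Babai's quasipolynomial algorithm [1], recently improved to time $n^{O(\log n)}$ by Hajiaghayi and JafariRaviz [9], does not by itself answer it. A fixed proof system cannot appeal to the correctness of an algorithm, and has to derive every step from its own rules. We answer the question in ordinary propositional logic, without extension variables.

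**Theorem 1.** *There is a constant $c$ such that for all non-isomorphic graphs $\mathcal G,\mathcal H$ on $n\ge 4$ vertices, $\mathrm{ISO}(\mathcal G,\mathcal H)$ has a Frege refutation of size at most $2^{(\log n)^c}$. The graphs may be directed and may have vertex and edge colours.*

The bound passes to all systems that simulate Frege, such as extended resolution and the Ideal Proof System [8]. So the exponential lower bounds above cannot be extended to any of them. Nor can these formulas separate Frege from extended Frege by more than a quasipolynomial amount. This last point is not suggested by the algorithms. Frege proofs manipulate formulas rather than circuits, and we know of no quasipolynomial-size formulas that decide graph isomorphism.

We obtain Theorem 1 from a statement about arbitrary permutation groups. Let $\mathfrak x,\mathfrak y$ be strings indexed by a set $\Omega$, and let $x$ be an $\Omega\times\Omega$ matrix of variables. The formula $\mathrm{Str}_\Omega(x)$ says that $x$ maps $\mathfrak x$ to $\mathfrak y$.

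**Theorem 2.** *Let $|\Omega|\le n$. For every coset $C$ of a subgroup of $\mathrm{Sym}(\Omega)$ there is a formula $M_C(x)$ of size $2^{(\log n)^{O(1)}}$, satisfied exactly by the permutation matrices of the elements of $C$, such that the following holds. If $C'$ is the set of elements of $C$ that map $\mathfrak x$ to $\mathfrak y$, then*
$$M_C(x)\wedge \mathrm{Str}_\Omega(x)\ \to\ M_{C'}(x)$$
*has a Frege proof of size $2^{(\log n)^{O(1)}}$. Here $M_\emptyset:=\bot$.*

The idea that we take from [15] is that an unknown isomorphism can be lifted, within the proof, to objects built from the vertices. Pairs are handled by products of variables and contracted sets by sums. The isomorphism axioms for the new objects are then derived from the old ones. Pago applies this to the objects built by a choiceless program. We apply it to the objects that a group-theoretic recursion builds, and we nest it only polylogarithmically often, so that extension variables are not needed.

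The recursion follows Luks [11] and uses Babai's local certificates [1]. Two further ingredients are needed.

- Frege systems can *prove* that suitable membership formulas define groups (Section 5). The subgroup series behind this goes back to the parallel membership test of Babai, Luks and Seress [2]. The short proofs are our contribution.
- The combinatorial part of Babai's algorithm is replaced by Lemmas 16 and 17 and one recursive call on a lifted domain. Lemma 16 is a variant of his Design Lemma.

The classification of finite simple groups is used to show that short refutations exist. It is not used inside them.

## 2 Preliminaries

Logarithms are to base 2 unless stated otherwise. We fix $n\ge4$ and put
$$N:=n^{1+\lceil\log n\rceil},\qquad t:=\lceil\log N\rceil+12 .$$
A quantity is *small* if it is at most $2^{(\log n)^{c}}$ for an absolute constant $c$. A product of polylogarithmically many factors with a common small bound is small. All membership formulas will concern groups of degree at most $N$.

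**Permutation groups.** Permutations act on the right, and cosets are right cosets. If $G$ acts on $\Delta$, then $G^\Delta$ is the induced group. A *giant* on $\Delta$ is $\mathrm{Alt}(\Delta)$ or $\mathrm{Sym}(\Delta)$. Let $\alpha(G)$ be the largest $k\ge5$ such that $\mathrm{Alt}(k)$ is a quotient of a subgroup of $G$, or $0$ if there is none. This parameter does not increase on passing to subgroups or quotients. We have $\alpha(\mathrm{Sym}(k))\le k$, and $\alpha(G)=\max\{\alpha(K),\alpha(G/K)\}$ for $K\trianglelefteq G$.

We use three consequences of the classification. The first is that every finite 6-transitive group is a giant [5]. The others are as follows.

**Theorem 3** (Cameron [5], Maróti [12]). *Let $P$ be primitive of degree $b$. Then either $|P|\le\max\{|M_{24}|,b^{1+\lfloor\log b\rfloor}\}$, or $\mathrm{Alt}(m)^r\le P\le \mathrm{Sym}(m)\wr\mathrm{Sym}(r)$, acting on the $r$-tuples of $k$-subsets of $[m]$ for some $1\le k<m$.*

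**Theorem 4** (Babai [1], Unaffected Stabilizer Theorem and Affected Orbits Lemma). *Let $A\le\mathrm{Sym}(\Omega)$ act as a giant on a set $T$ with $|T|>\max\{8,2+\log|\Omega|\}$. Call $u\in\Omega$* affected *if its stabiliser $A_u$ does not act as a giant on $T$.*

1. *The pointwise stabiliser of the unaffected points acts as a giant on $T$.*
2. *If $O$ is an orbit of affected points, then the kernel of the action on $T$ has orbits of size at most $|O|/|T|$ in $O$.*

**Corollary 5.** *Let $G$ be transitive on $O$, where $|O|\le N$, and primitive on a block system $\mathcal B$ of $O$. Either $G^{\mathcal B}$ is small, or there are disjoint families $\Gamma_1,\dots,\Gamma_r$, each consisting of $m\ge3t$ subsets of $O$, with the following properties.*

- *$r\le\log N$ and $mr\le N$.*
- *$G^{\mathcal B}$ acts faithfully on $\Gamma_1\cup\dots\cup\Gamma_r$, as a subgroup of $\mathrm{Sym}(m)\wr\mathrm{Sym}(r)$ containing $\mathrm{Alt}(m)^r$.*
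- *The pointwise stabiliser of $\Gamma_1$ has orbits of size at most $|O|/m$ in $O$.*

*Proof.* In the second case of Theorem 3 we have $m^r\le N$ and $|P|\le(m!)^r r!$, which is small if $m<3t$. Otherwise, for $c\in[r]$ and $\gamma\in[m]$, take the union of the blocks whose $c$-th entry contains $\gamma$. For fixed $c$ these sets form $\Gamma_c$. An element fixing $\Gamma_1$ pointwise preserves the first entry of every block, and there are $\binom mk\ge m$ possible first entries. ∎

**Counting logic.** $\mathcal C^k$ is first-order logic with $k$ variables and counting quantifiers $\exists^{\ge i}$. Below, *definable* and *type* refer to $\mathcal C^{t+1}$. In a finite structure, the definable relations are exactly the unions of types.

## 3 Frege systems

A Frege system is a sound and implicationally complete propositional calculus with finitely many axiom schemes and rules. All such systems are polynomially equivalent [6]. Size is the number of symbols, and a proof is *short* if its size is small.

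We use the following standard facts freely. Substituting formulas of size at most $q$ into a proof multiplies its size by at most $q$. There are polynomial-size proofs for evaluating variable-free formulas, for replacing equivalent subformulas, and for the pigeonhole principle [4]. Case distinctions and chains of implications cost polynomially much in their length.

Let $x=(x_{uv})_{u,v\in\Omega}$ be a matrix of formulas. We read $x_{uv}$ as $u^x=v$. The formula $\mathrm{Perm}(x)$ says that every row and every column has exactly one true entry. Fixed permutations, called *constants*, are matrices of truth values. Equality is entrywise equivalence, the inverse is the transpose, and
$$(xy)_{uw}:=\bigvee_v (x_{uv}\wedge y_{vw}).$$
The group laws have short proofs.

A *letter* over a small set $S\ni1$ of constants is given by a list of formulas, one for each $s\in S$. Its value is the first $s$ whose formula is true, and $1$ if there is none. A *word* is a sequence of letters, identified with its product. Products of $L$ factors are bracketed as balanced trees, which costs a factor $N^{O(\log L)}$ in size. This is small when $L$ is small. Writing prefixes with the same tree, $O(\log L)$ uses of associativity show that each prefix is the previous prefix times the next factor.

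**Definition 6** (Lifting, after [15]). An *object* is a point of $\Omega$, a tuple of objects of polylogarithmic length, or a small set of objects. We only use nesting depth at most two. Define $[u^x=v]:=x_{uv}$ for points, and
$$[(a_1,\dots,a_k)^x=(b_1,\dots,b_k)]:=\bigwedge_i[a_i^x=b_i],$$
$$[A^x=B]:=\bigwedge_{a\in A}\bigvee_{b\in B}[a^x=b]\ \wedge\ \bigwedge_{b\in B}\bigvee_{a\in A}[a^x=b].$$
For objects of different kinds the formula is $\bot$. For a small set $\Delta$ of objects, $x^\Delta$ is the matrix $([a^x=b])_{a,b\in\Delta}$. We say that $x$ *permutes* $\Delta$ if $\mathrm{Perm}(x^\Delta)$ holds.

**Lemma 7.** *From $\mathrm{Perm}(x)$ and $\mathrm{Perm}(y)$ there are short derivations of*

1. *$[a^x=b]\leftrightarrow[b^{x^{-1}}=a]$;*
2. *$\neg([a^x=b]\wedge[a^x=b'])$ for $b\ne b'$;*
3. *$[a^x=b]\to([b^y=c]\leftrightarrow[a^{xy}=c])$.*

*Hence, if $x$ and $y$ permute $\Delta$, then provably $xy$ does too, and $(xy)^\Delta=x^\Delta y^\Delta$.*

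*Proof.* Use induction on the nesting depth. The claims are immediate for points and follow entrywise for tuples. For sets, (1) holds by the symmetry of the definition. For (2), take an element of $b\setminus b'$, without loss of generality. It is the image of an element of $a$, which also has an image in $b'$. This contradicts (2) one level down. For (3), distinguish cases according to the image and preimage of each element, and apply (3) one level down. ∎

## 4 Applying Frege systems to the graph isomorphism problem

**Definition 8.** Let $\mathcal G,\mathcal H$ be graphs on the vertex set $V$. The CNF $\mathrm{ISO}(\mathcal G,\mathcal H)$ consists of the clauses of $\mathrm{Perm}(x)$, together with $\neg x_{uv}\vee\neg x_{u'v'}$ whenever $\{(u,v),(u',v')\}$ is not a partial isomorphism.

Torán's encoding [18] asks only for totality and injectivity. The other clauses of $\mathrm{Perm}(x)$ then follow by the pigeonhole principle, so Theorem 1 covers his encoding as well.

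The next lemma is the Frege counterpart of the simulation of counting logic by Berkholz and Grohe [3]. A *coloured structure* on $\Gamma$ assigns a colour to each injective $t$-tuple. We regard each colour as a $t$-ary relation.

**Lemma 9.** *Let $\mathfrak X,\mathfrak Y$ be coloured structures on $\Gamma$, with $|\Gamma|\le N$. Assume $\mathrm{Perm}(a)$, and assume $\neg[z^a=z']$ whenever the colour of $z$ in $\mathfrak X$ differs from that of $z'$ in $\mathfrak Y$. Then $\neg[z^a=z']$ has a short derivation whenever $z$ and $z'$ have different types.*

*Proof.* Treat the pairs $z,z'$ of partial assignments to the $t+1$ variables in order of the size of a smallest distinguishing formula. If this formula is atomic, use the assumptions. Otherwise it has the form $\exists^{\ge i}v\,\psi$, and its witness sets $U$ for $z$ and $U'$ for $z'$ have different sizes.

The formula $\psi$ distinguishes $z[v/u]$ from $z'[v/u']$ whenever exactly one of $u\in U$ and $u'\in U'$ holds. These pairs have been treated already. So $z^a=z'$ implies that $a$ maps $U$ bijectively onto $U'$, contradicting the pigeonhole principle. Each pair is treated once, and the number of pairs is small. ∎

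## 5 Permutation groups in Frege systems

### 5.1 Membership formulas

**Definition 10.** A *calculus* for $G\le\mathrm{Sym}(\Omega)$ consists of a generating set $S\ni1$, a word $w(x)$ over $S$, and proofs of $M_G(x)\to M_G(xs)$ for all $s\in S$, where
$$M_G(x):=\mathrm{Perm}(x)\wedge x=w(x).$$
We also require that $M_G(1)$ is true.

The formula $M_G$ then defines $G$: its solutions lie in $G$, include $1$, and are closed under the generators.

The word $w(x)$ gives an induction principle. Suppose that we have proofs of $P(1)$ and of $\mathrm{Perm}(y)\wedge P(y)\to P(ys)$ for all $s\in S$, where $P$ may have further variables. Substituting the prefixes of $w(x)$ for $y$ and chaining the implications proves $M_G(x)\to P(x)$. We call this *induction over $G$*. It does not use the proofs in Definition 10.

**Lemma 11.** *Suppose that $N$, $|S|$ and the size of $M_G$ are at most $f$, and that the proofs in the calculus have size at most $p$. Then the following have proofs of size $f^{O(1)}(p+1)$, where $g$ is any constant normalising $G$:*
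$$M_G(x)\wedge M_G(y)\to M_G(xy),\qquad M_G(x)\to M_G(x^{-1}),\qquad M_G(x)\to M_G(gxg^{-1}).$$

*Proof.* For products, use induction over $G$ with $P(y):=M_G(x)\to M_G(xy)$. For the others use $P(y):=M_G(y^{-1})$ and $P(y):=M_G(gyg^{-1})$. Their induction steps follow from closure under products and the true variable-free formulas $M_G(s^{-1})$ and $M_G(gsg^{-1})$. In total, $f^{O(1)}$ instances of the given proofs are used, with substituted formulas of size $f^{O(1)}$. ∎

We construct calculi along a short subgroup series. A homomorphism $c$ from $G$ onto a simple group $T$ is *readable* if it factors through $G^\Delta$, for a $G$-invariant set $\Delta$ of at most $N$ objects, in one of these ways:

- **(a)** $G^\Delta$ is small;
- **(b)** $T=\{\pm1\}$ and $c(g)$ is the sign of $g^\Delta$;
- **(c)** $T=G^\Delta=\mathrm{Alt}(\Delta)$ and $c(g)=g^\Delta$.

**Lemma 12.** *Every group $G$ of degree at most $N$ has a series $G=G_0\trianglerighteq\dots\trianglerighteq G_\ell=1$ of polylogarithmic length, in which each $G_i/G_{i+1}$ is a direct product of at most $N$ simple groups with readable projections from $G_i$.*

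*Proof.* We proceed in phases. Let $H$ be the group at the start of a phase. On each nontrivial $H$-orbit $O$, choose a block system on which $H$ induces a primitive group $P_O$. By Corollary 5, $P_O$ has polylogarithmic composition length. The phase ends when the current group fixes all these blocks. The largest orbit size has then at least halved, so there are at most $\log N$ phases.

Let $H'$ be the current group. It is subnormal in $H$. For every $O$ such that the image $J$ of $H'$ in $P_O$ is nontrivial, we choose a readable homomorphism that factors through $J$.

If $P_O$ is small, any simple quotient of $J$ is of type (a). Otherwise take $\Gamma_1,\dots,\Gamma_r$ from Corollary 5. If $J$ moves one of these families, use type (a) with $\Delta=\{\Gamma_1,\dots,\Gamma_r\}$. If not, then $J$ acts nontrivially on some $\Gamma_c$. It induces a subnormal subgroup of a giant there, hence a giant, and we use type (b) or (c).

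The next group is the intersection of the chosen kernels. Each nontrivial $J$ is replaced by a proper normal subgroup, so a phase has polylogarithmically many steps. Finally, list the kernels and discard each one that contains the intersection of those kept before it. The kernels are maximal normal subgroups, so $H'$ maps onto the direct product of the remaining quotients. ∎

Large alternating factors cannot be handled by a multiplication table. For them we use the following lemma, proved in the appendix. Its last part is a fellow-traveller property of the kind used for automatic groups.

**Lemma 13.** *Let $|\Delta|=m\le N$, and let $Z$ be the set of products of zero or two transpositions of $\Delta$. There are small formulas for which the following have short derivations from $\mathrm{Perm}(a)$.*

1. *$a$ equals a word whose letters are $1$ or transpositions $(u\ v)$ with $v=u^{a^k}$ for some $k\le m$.*
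2. *A value $\mathrm{sgn}(a)\in\{\pm1\}$ satisfies $\mathrm{sgn}(1)=1$ and $\mathrm{sgn}(ag)=\mathrm{sgn}(a)\,\mathrm{sgn}(g)$ for each constant $g$.*
3. *There are letters $e_2(a),\dots,e_m(a)$ over $Z$, all equal to $1$ for $a=1$, and for each $g\in Z$ there are letters $r_1,\dots,r_m$ over $ZZ$, such that $\mathrm{sgn}(a)=1$ implies*
$$r_1=1,\qquad r_m=g,\qquad e_i(a)\,r_i=r_{i-1}\,e_i(ag)\quad(2\le i\le m).$$

**Lemma 14.** *Every group of degree at most $N$ has a calculus with a small generating set, small formulas and short proofs.*

*Proof.* The trivial group has the empty word. We move up the series of Lemma 12. Write $G:=G_i$ and $K:=G_{i+1}$, and suppose that $K$ has a calculus. Let $G/K=T_1\times\dots\times T_r$, with projections $c_j$. For $a\in T_j$ fix a preimage $\lambda_j(a)\in G$ of $(1,\dots,a,\dots,1)$, with $\lambda_j(1)=1$.

Write $x\equiv y$ for $M_K(xy^{-1})$. By Lemma 11, this is provably an equivalence relation on permutations. It is preserved by right multiplication. It is also preserved by left multiplication with constants from $G$, and hence with words over $G$. True congruences between constants are proved by evaluation.

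**Reading the coordinates.** Let $\Delta$ be the set belonging to $c_j$. Let $D_j(x)$ say that $x$ permutes $\Delta$. In type (a) it also says that $x^\Delta$ is one of the elements of $G^\Delta$, and in type (c) that $\mathrm{sgn}(x^\Delta)=1$. Define $c_j(x)$ by a table in type (a), as $\mathrm{sgn}(x^\Delta)$ in type (b), and as $x^\Delta$ in type (c). For each constant $g\in G$, Lemmas 7 and 13(2) give a short proof of
$$D_j(x)\ \to\ D_j(xg)\wedge c_j(xg)=c_j(x)c_j(g).\tag{1}$$

**Words for one factor.** In types (a) and (b), put $Z_j:=T_j$ and $\sigma_j(a):=\lambda_j(a)$. In type (c), put $Z_j:=Z$ and $\sigma_j(a):=\lambda_j(e_2(a))\cdots\lambda_j(e_m(a))$. For $a=c_j(x)$ and $g\in Z_j$, we derive from $D_j(x)$ that
$$\sigma_j(a)\,\lambda_j(g)\equiv\sigma_j(ag).\tag{2}$$
In types (a) and (b) this is a case distinction on $a$. In type (c), a case distinction on the four letters in Lemma 13(3) gives
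$$\lambda_j(e_i(a))\,\lambda_j(r_i)\equiv\lambda_j(r_{i-1})\,\lambda_j(e_i(ag)).$$
Applying this for $i=m,\dots,2$ moves $\lambda_j(r_m)=\lambda_j(g)$ to the left end, where it becomes $\lambda_j(r_1)=1$. This proves (2).

**The calculus for $G$.** Put
$$\sigma(x):=\sigma_1(c_1(x))\cdots\sigma_r(c_r(x)),\qquad w_G(x):=w_K\big(x\sigma(x)^{-1}\big)\,\sigma(x),\qquad S_G:=S_K\cup\bigcup_j\lambda_j(Z_j).$$
For permutations $x$, the formula $M_G(x)$ is provably equivalent to $x\equiv\sigma(x)$. It is true for $x=1$. Induction over $G$, using (1), proves $M_G(x)\to\bigwedge_jD_j(x)$.

Now assume $M_G(x)$ and let $s\in S_G$. If $s\in S_K$, then $\sigma(xs)=\sigma(x)$ by (1), and $xs\equiv\sigma(x)s\equiv\sigma(x)$. If $s=\lambda_j(g)$, then $s$ commutes modulo $K$ with every letter of $\sigma_{j'}$ for $j'\ne j$. Move it next to $\sigma_j$ and apply (2) and (1). This gives $xs\equiv\sigma(x)s\equiv\sigma(xs)$. In both cases we obtain $M_G(xs)$.

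**Sizes.** There is a small $q$, independent of $i$, with the following properties. Each step adds at most $q$ generators and $q$ letters. The new letters have size at most $q$, and the sizes of the old letters are multiplied by at most $q$. Since $\ell$ is polylogarithmic, one small number $f$ bounds all generating sets and formulas along the series. By Lemma 11, the proof sizes satisfy $p_i\le f^{O(1)}(p_{i+1}+1)$. Hence $p_0\le f^{O(\ell)}$, which is small. ∎

### 5.2 Reasoning about cosets

Fix such a calculus for every group. For a coset $C=G\sigma$ with a fixed representative, let $M_C(x):=M_G(x\sigma^{-1})$. Within derivations we write $x\in C$ for $M_C(x)$. We refer to Lemma 11 as *closure*.

**Lemma 15.** *Let $C=G\sigma$. The following have short proofs.*

- **Inclusion.** *$x\in C\to x\in D$, for every coset $D\supseteq C$.*
- **Branching.** *$x\in C\to\bigvee_\tau x\in H\tau\sigma$, if $H\le G$ has small index and $\tau$ runs through a transversal.*
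- **Evaluation.** *$x\in C\to[a^x=a^\sigma]$, if $G$ fixes the object $a$.*
- **Transport.** *$x\in C\wedge\bigwedge_i[a_i^x=b_i]\to x\in C'$, for a small list of objects $a_i$ with small $G$-orbits. Here $C'=\{g\in C: a_i^g=b_i\text{ for all }i\}$.*
- **Image.** *$x\in G\to x^\Delta\in G^\Delta$, for a $G$-invariant set $\Delta$ of at most $N$ objects.*
- **Section.** *$a\in G^\Delta\to(\hat a\in G\wedge\hat a^\Delta=a)$, for such a set $\Delta$ and a suitable small matrix $\hat a$ of formulas in $a$.*
- **Partition.** *If $x$ is a permutation preserving each class of a fixed partition, then $x\in Y$, where $Y$ is the group of all such permutations.*

*Proof.* For Inclusion, let $D=G'\sigma'$. Then $G\le G'$ and $\sigma\sigma'^{-1}\in G'$. Use induction over $G$ with $P(y):=y\in G'$, and then closure. In particular, the choice of representatives does not matter.

For Branching, use $P(y):=\bigvee_\tau y\tau^{-1}\in H$. If $\tau s=h\tau'$ with $h\in H$, then $ys\tau'^{-1}=(y\tau^{-1})h$, which gives the induction step. Evaluation and Image follow by induction over $G$ and Lemma 7.

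For Transport, treat one object at a time. Branch over its stabiliser. By Evaluation and Lemma 7(2), at most one coset is compatible with the prescribed image.

For Section, replace each letter of the word $w(a)$ of $G^\Delta$ by a fixed preimage in $G$, and use closure and Lemma 7. For Partition, induction on $k$ shows that $u^{x^k}$ lies in the class of $u$. So all letters in Lemma 13(1) lie in $Y$, and closure applies. ∎

## 6 Properties of coloured structures

The lemmas in this section are ordinary combinatorial facts. They tell us which derivation to write down and need not be proved within the Frege system.

A family $\mathcal F$ of subsets of $\Gamma$ is *definable over* a tuple $z$ if
$$\mathcal F=\big\{\{v:\psi(z,u,v)\}\ :\ \theta(z,u)\big\}$$
for some $\mathcal C^{t+1}$-formulas $\theta,\psi$. Its *atoms* are the classes of points that belong to exactly the same members. With $m=|\Gamma|$, we call $\mathcal F$ *splitting* if it has at most $2m/3$ members and all its atoms have size at most $2m/3$.

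**Lemma 16.** *Let $\mathfrak X$ be a coloured structure on $m\ge3t$ points. At least one of the following holds.*

1. *There is a set $\Gamma_0$, definable without parameters, with $|\Gamma_0|>2m/3$ and $\mathrm{Sym}(\Gamma_0)\le\mathrm{Aut}(\mathfrak X)$.*
2. *There is a splitting family definable over a tuple of length at most $t-1$.*

*Proof.* Suppose that (2) fails, and let $|z|\le t-1$. No set definable over $z$ has size in $[m/3,2m/3]$, since it would form a splitting family on its own. The types over $z$ cannot all have size less than $m/3$, because a union of them would then have size in this interval. So one type $C(z)$ has more than $2m/3$ elements.

Its complement $E(z)$ has fewer than $m/3$ elements. It contains every set of size at most $2m/3$ that is definable over $z$, and in particular the entries of $z$. Whether $v\in E(z)$ depends only on the type of $(z,v)$, so this relation is definable.

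Now let $|z|\le t-2$, and let $y$ be $z$ or $(z,u)$ for a point $u$. We claim that
$$\bigcup_{v\in E(y)}E(z,v)\subseteq E(y).\tag{3}$$
The family $\{E(z,v):v\in E(y)\}$ is definable over $y$ and has fewer than $m/3$ members. It is not splitting, so it has an atom of size greater than $2m/3$. This atom is too large to lie in a member, so it is the complement of the union. Thus the union has size less than $m/3$. It is definable over $y$, and (3) follows.

Taking $y=z$ gives $E(z,u)\subseteq E(z)$ for $u\in E(z)$. Taking $y=(z,u)$ shows that $v\in E(z,u)$ implies $E(z,v)\subseteq E(z,u)$. If $u,v\in C(z)$, these two sets have the same size, so they are then equal. As $u\in E(z,u)$, the sets $E(z,u)\cap C(z)$ for $u\in C(z)$ partition $C(z)$. They have a common size $e<m/3$. If $e\ge2$, they form a splitting family. Hence $e=1$, and
$$E(z,u)\subseteq E(z)\cup\{u\}\qquad\text{for every }u.$$

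Let $\Gamma_0$ be the set $C(z)$ for the empty tuple $z$. By induction on the length, $C(z)$ contains every point of $\Gamma_0$ not occurring in $z$, whenever $|z|\le t-1$. So the colour of an injective $t$-tuple is unchanged if we replace an entry from $\Gamma_0$ by an unused point of $\Gamma_0$. Since $|\Gamma_0|>t$, the effect of a transposition of $\Gamma_0$ on a tuple can be achieved by at most three such replacements. This proves (1). ∎

The next lemma encodes a set family by a string of small length. It uses the familiar halving argument for identifying one vector in a set.

**Lemma 17.** *Let $S_1,\dots,S_f$ and $S'_1,\dots,S'_f$ be subsets of an $m$-element set $\Gamma$, and let $s=\lfloor\log 2m\rfloor$. Suppose that*
$$|S_{p_1}\cap\dots\cap S_{p_s}|=|S'_{p_1}\cap\dots\cap S'_{p_s}|\qquad\text{for all }p\in[f]^s.$$
*Then some $\delta\in\mathrm{Sym}(\Gamma)$ maps $S_p$ to $S'_p$ for every $p\in[f]$.*

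*Proof.* For $v\in\{0,1\}^f$, let $\nu(v)$ be the number of points with incidence vector $v$ in the first list, minus the number in the second. We must show that $\nu=0$. By assumption, $\sum_v\nu(v)q(v)=0$ for every polynomial $q$ of degree at most $s$.

Suppose that the support of $\nu$ is nonempty. It has at most $2m$ elements. Repeatedly choose a coordinate that is not constant on the remaining vectors, and keep the smaller side. After at most $s$ steps a single vector $v$ remains. The indicator polynomial of the chosen coordinate values has degree at most $s$. It gives $\nu(v)=0$, a contradiction. ∎

We now recall Babai's local certificates [1], in the form of a colouring. Let $G\le\mathrm{Sym}(\Omega)$, with $|\Omega|\le N$, induce $\mathrm{Alt}(\Gamma)$ on a family $\Gamma$ of at least $3t$ subsets of $\Omega$. Let $W\subseteq\Omega$ be $G$-invariant, and let $\mathfrak x$ be a string on $\Omega$. For a $t$-subset $T\subseteq\Gamma$, start with $V_0:=\emptyset$ and put
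$$A_s:=\{g\in G:\ T^g=T\text{ and }\mathfrak x(u^g)=\mathfrak x(u)\text{ for all }u\in V_s\}.$$
Stop if $A_s$ is not a giant on $T$, or if all points of $W$ affected for $A_s$ lie in $V_s$. Otherwise let $V_{s+1}$ be the set of these affected points.

A point that is affected for a group is affected for its subgroups. By induction, $V_{s+1}$ is therefore an $A_s$-invariant proper superset of $V_s$, and $A_{s+1}$ is the subgroup of $A_s$ that preserves $\mathfrak x$ on $V_{s+1}$. The process stops within $N$ rounds. Call the final set and group $V_{\mathfrak x}(T)$ and $A(T)$.

If $z$ is an ordering of $T$, let $\mathrm{col}_{\mathfrak x}(z)$ be the $G$-orbit of the pair consisting of $z$ and the partial string $\mathfrak x|_{V_{\mathfrak x}(T)}$. Let $B$ be the group of elements of $G$ that preserve $\mathfrak x$ on $W$.

**Lemma 18.**

1. *If $g\in G$ satisfies $\mathfrak x(u)=\mathfrak y(u^g)$ for all $u\in V_{\mathfrak x}(T)$, then $\mathrm{col}_{\mathfrak x}(z)=\mathrm{col}_{\mathfrak y}(z^g)$. In particular, $B$ preserves $\mathrm{col}_{\mathfrak x}$.*
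2. *If $\Gamma_0\subseteq\Gamma$ is $B$-invariant, $|\Gamma_0|\ge t$, and $\mathrm{Sym}(\Gamma_0)$ preserves $\mathrm{col}_{\mathfrak x}$, then $B$ is a giant on $\Gamma_0$.*

*Proof.* (1) The process reads the string only on its final set. By induction on $s$, the process for $\mathfrak y$ and $T^g$ therefore produces $V_s^g$ and $g^{-1}A_sg$, and it stops in the same round.

(2) Let $T$ be a $t$-subset of $\Gamma_0$. All orderings of $T$ have the same colour, so $A(T)$ induces $\mathrm{Sym}(T)$. The process must have stopped because all affected points of $W$ lie in $V_{\mathfrak x}(T)$. By Theorem 4(1), the pointwise stabiliser in $A(T)$ of the unaffected points is a giant on $T$. It preserves $\mathfrak x$ on $V_{\mathfrak x}(T)$ and fixes the rest of $W$, so it lies in $B$.

Any two injective 6-tuples over $\Gamma_0$ lie in a common set $T$, since $t\ge12$. Hence $B$ is 6-transitive on $\Gamma_0$, and so it is a giant. ∎

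## 7 Refuting graph isomorphism in Frege systems – Proof of Theorem 1

An *instance* consists of a coset $C$ of a group $G\le\mathrm{Sym}(\Omega)$ with $|\Omega|\le N$, a $G$-invariant set $W\subseteq\Omega$, and two strings $\mathfrak x,\mathfrak y$. Put
$$C[W]:=\{g\in C:\ \mathfrak x(u)=\mathfrak y(u^g)\text{ for all }u\in W\}.$$
This is empty or a coset of the subgroup of $G$ that preserves $\mathfrak x$ on $W$. Let $\mathrm{Str}_W(x)$ be the conjunction of all $\neg x_{uv}$ with $u\in W$ and $\mathfrak x(u)\ne\mathfrak y(v)$. The *claim* of the instance is
$$x\in C\ \wedge\ \mathrm{Str}_W(x)\ \to\ x\in C[W].$$

Let $h:=\lceil\log_{3/2}N\rceil$. The instance has *level* $(i,j,l)\in\{0,\dots,h\}^3$ if:

- $\alpha(G)\le\min\{n,(3/2)^i\}$;
- the $G$-orbits in $W$ have size at most $2^j$;
- if $j\ge1$, there is $K\trianglelefteq G$ whose orbits in $W$ have size at most $2^{j-1}$, with $\alpha(G/K)\le(3/2)^l$.

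An instance may have several levels. For $l=h$, the last condition holds with $K=1$. Levels are inherited by cosets of subgroups and by invariant subsets of $W$. We order levels lexicographically. The main technical statement is the following.

**Lemma 19.** *There is a small number $Q$ with the following property. The claim of an instance of level $(i,j,l)$ has a derivation of size at most $Q$ from at most $Q$ premises. Each premise arises from the claim of an instance of smaller level by substituting formulas of size at most $Q$.*

We first deduce the theorems and then prove the lemma.

*Proof of Theorem 2.* Each level multiplies the bound on the proof size by at most $Q^{O(1)}$, and there are $(h+1)^3$ levels. So all claims with a level have proofs of size $Q^{O(h^3)}$, which is small. If $|\Omega|\le n$, the instance with $W=\Omega$ has level $(h,h,h)$. ∎

*Proof of Theorem 1.* Let $\Omega:=V^2$ and $G:=\mathrm{Sym}(V)^\Omega$. Let $\mathfrak x$ and $\mathfrak y$ record the atomic types of the vertex pairs in $\mathcal G$ and $\mathcal H$. From $\mathrm{ISO}(\mathcal G,\mathcal H)$ we derive $x^\Omega\in G$ by Partition and Image. The remaining clauses give $\mathrm{Str}_\Omega(x^\Omega)$. As the graphs are non-isomorphic, $G[\Omega]=\emptyset$. Theorem 2, with $n^2$ in place of $n$ and $x^\Omega$ substituted for the variables, yields $\bot$. ∎

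*Proof of Lemma 19.* Call an instance *lower* if it has a level smaller than $(i,j,l)$. We argue under the hypotheses $x\in C$ and $\mathrm{Str}_W(x)$. A case in which we reach a contradiction, or membership in the empty set, is finished.

We use two simple reductions. First, a coset $G\sigma$ can be replaced by $G$, by renaming $x$ to $x\sigma^{-1}$ and shifting $\mathfrak y$. Second, suppose we have derived that $x$ lies in one of a small number of cosets $C'\subseteq C$. Then it suffices to have the claims for these cosets, because $C'[W]\subseteq C[W]$ and Inclusion applies.

**Orbits and blocks.** If $j=0$, then $G$ fixes $W$ pointwise, and Evaluation proves the claim. Let $j\ge1$. We process $W$ one orbit at a time, always taking an unprocessed orbit $O$ of the group of the current coset $C'$ and replacing $C'$ by $C'[O]$. This takes at most $N$ steps, all of the same level. So we may assume that $C=G$ and that $G$ is transitive on $W$. We may also assume $|W|>2^{j-1}$, since otherwise the instance is itself lower.

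The $K$-orbits then form a block system with at least two blocks. Coarsen it to a system $\mathcal B$ with at least two blocks on which $G$ is primitive. The group $G^{\mathcal B}$ is a quotient of $G/K$. If it is small, branch over the kernel of this action. The kernel has orbits of size at most $|W|/2$ in $W$, so the resulting instances have level $(i,j-1,h)$.

Otherwise apply Corollary 5 and put $\Gamma:=\Gamma_1$. Since $\mathrm{Alt}(m)\le G^{\mathcal B}$, we have
$$3t\le m\le\min\{n,(3/2)^i,(3/2)^l\}.$$
Branch over the preimage of $\mathrm{Alt}(m)^r$, which has index at most $2^rr!$. Shift again, and call this subgroup $G$. Now $G^\Gamma=\mathrm{Alt}(\Gamma)$, and the kernel $K_\Gamma$ of this action has orbits of size at most $|W|/m\le2^{j-1}$ in $W$. Consequently:

> $(\star)$ If $H\le G$ and $\alpha(H^\Gamma)\le2m/3$, then every instance on $W$ with a coset of $H$ is lower.

Indeed, $H\cap K_\Gamma$ witnesses the level $(i,j,l-1)$.

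**Derivation of the isomorphism axioms on $\Gamma$.** Put $a:=x^\Gamma$. By Image we have $a\in\mathrm{Alt}(\Gamma)$. Let $\mathfrak X$ and $\mathfrak Y$ be the coloured structures given by $\mathrm{col}_{\mathfrak x}$ and $\mathrm{col}_{\mathfrak y}$. We derive $\neg[z^a=z']$ for all injective $t$-tuples with $\mathrm{col}_{\mathfrak x}(z)\ne\mathrm{col}_{\mathfrak y}(z')$.

Assume $z^a=z'$, and let $T,T'$ be the underlying sets. With $V_s$ and $A_s$ defined from $\mathfrak x$ and $T$ as in Section 6, put
$$C_s:=\{g\in G:\ T^g=T'\text{ and }\mathfrak x(u)=\mathfrak y(u^g)\text{ for all }u\in V_s\}.$$
This is empty or a coset of $A_s$. Transport gives $x\in C_0$.

Suppose we have derived $x\in C_s$ and the process continues. Branch over the kernel of the action of $A_s$ on $T$, which has index at most $t!$. By Theorem 4(2), its orbits in $V_{s+1}$ have size at most $|W|/t\le2^{j-1}$. The instances on $V_{s+1}$ with cosets of this kernel are therefore lower. Their claims and Inclusion give $x\in C_s[V_{s+1}]=C_{s+1}$.

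By Lemma 18(1), no element of the last set $C_s$ maps $z$ to $z'$. Transport now gives a contradiction, as required.

The number of pairs $z,z'$ is small, so all assumptions of Lemma 9 have been derived. We distinguish the two cases of Lemma 16 for $\mathfrak X$.

**Case 1: A large symmetric set $\Gamma_0$.** Let $\Gamma_0'$ be the set that the defining formula of $\Gamma_0$ defines in $\mathfrak Y$. By Lemma 9, we derive that $a$ maps $\Gamma_0$ onto $\Gamma_0'$. If their sizes differ, this contradicts the pigeonhole principle. Otherwise fix $\sigma\in G$ with $\Gamma_0^\sigma=\Gamma_0'$. Then $y:=x\sigma^{-1}$ permutes $\Gamma_0$.

Let $B$ be the subgroup of $G$ preserving $\mathfrak x$ on $W$. By Lemma 18(1) it preserves the definable set $\Gamma_0$, and by Lemma 18(2) it is a giant there. Partition and Branching give $y^{\Gamma_0}\in B^{\Gamma_0}\tau$ for one of at most two constants $\tau\in\mathrm{Sym}(\Gamma_0)$. Section gives a matrix $b$ of formulas with
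$$b\in B,\qquad b^{\Gamma_0}=y^{\Gamma_0}\tau^{-1}.$$

Put $x':=b^{-1}x$. By Inclusion and closure, $x'\in G$. By Evaluation, $b$ preserves each set $\{u\in W:\mathfrak x(u)=c\}$, so $\mathrm{Str}_W(x')$ holds. Moreover, $x'$ maps each $\gamma\in\Gamma_0$ to the fixed point $\gamma^{\tau\sigma}$ of $\Gamma$.

Transport places $x'$ in a coset $C'\subseteq G$ of the pointwise stabiliser of $\Gamma_0$, or gives a contradiction. This stabiliser moves fewer than $m/3$ points of $\Gamma$, so $(\star)$ applies. Substituting $x'$ into the claim for $C'$ gives $x'\in C'[W]\subseteq G[W]$. If $G[W]$ is nonempty, it is a coset of $B$, and closure gives $x=bx'\in G[W]$.

**Case 2: A splitting family $\mathcal F$.** Let $\mathcal F$ be defined over $z$ by $\theta,\psi$. We distinguish a small number of cases according to the value $z'$ of $z^a$. Let $\mathcal F'$ be the family that the same formulas define over $z'$ in $\mathfrak Y$.

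Consider the member of $\mathcal F$ with index $u$, and distinguish cases according to $u'=u^a$. Lemma 9 shows that $u'$ satisfies $\theta(z',u')$ and that $a$ maps our member onto the member of $\mathcal F'$ with index $u'$. The same argument applies to preimages. Thus $a$ induces a bijection $\mathcal F\to\mathcal F'$. By the pigeonhole principle, we may assume that the two families have equal size.

Let $L\le\mathrm{Sym}(\Gamma)$ be the group of permutations that permute $\mathcal F$. The kernel $Y$ of its action on $\mathcal F$ is the product of the symmetric groups on the atoms, and $L/Y$ embeds in $\mathrm{Sym}(\mathcal F)$. As $\mathcal F$ is splitting, $\alpha(L)\le2m/3$. We first confine $a$ to a coset of $L$ and then pull this back to $x$.

***Step 2.1: The instance on the lifted domain.*** Fix a bijection $\beta:\mathcal F\to\mathcal F'$. If some $\delta_0\in\mathrm{Sym}(\Gamma)$ maps $\mathcal F$ to $\mathcal F'$, fix one and let $\beta$ be induced by it. Define the permutation $\rho$ of $\mathcal F$ by $S^\rho:=\beta^{-1}(S^a)$.

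Let $s:=\lfloor\log2m\rfloor$ and $\Omega':=\mathcal F^s$. Then $|\Omega'|\le n^s\le N$. Define strings on $\Omega'$ by
$$\mathfrak u(S_1,\dots,S_s):=|S_1\cap\dots\cap S_s|,\qquad\mathfrak v(S_1,\dots,S_s):=|\beta(S_1)\cap\dots\cap\beta(S_s)|.$$
If $a$ maps each $S_p$ onto $S_p'$, then it maps their intersections onto each other. So the pigeonhole principle gives $\mathrm{Str}_{\Omega'}(\rho^{\Omega'})$ for these strings. Partition and Image give $\rho^{\Omega'}\in\mathrm{Sym}(\mathcal F)^{\Omega'}$.

Since $|\mathcal F|\le2m/3\le(3/2)^{i-1}$, the instance with this group and these strings has level $(i-1,h,h)$. Substitute $\rho^{\Omega'}$ into its claim. By Lemma 17, the set in the conclusion is empty if $\delta_0$ does not exist, and it is $L^{\Omega'}$ otherwise. In the first case we are finished.

In the second case, $\rho=(a\delta_0^{-1})^{\mathcal F}$. Section gives $c\in L$ with $c^{\Omega'}=\rho^{\Omega'}$. Considering the tuples $(S,\dots,S)$, we see that $c^{-1}a\delta_0^{-1}$ fixes every member of $\mathcal F$. Hence it preserves every atom, and it lies in $Y\le L$ by Partition. Closure gives $a\in L\delta_0$.

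***Step 2.2: Returning to $\Omega$.*** Branch over $L_0:=L\cap\mathrm{Alt}(\Gamma)$, and consider the case $a\in L_0\delta$. Since $a\in\mathrm{Alt}(\Gamma)$, Inclusion and closure give $\delta\in\mathrm{Alt}(\Gamma)$. If $\delta$ is odd, this is a false variable-free formula, and the case is finished.

Otherwise fix $\sigma\in G$ with $\sigma^\Gamma=\delta$, and let $H\le G$ be the preimage of $L_0$. Then $H^\Gamma=L_0$, and Section gives $b\in H$ with $b^\Gamma=a\delta^{-1}$. The permutation $b^{-1}x\sigma^{-1}$ lies in $G$ and fixes $\Gamma$ pointwise. By Transport it lies in $K_\Gamma\le H$, so $x\in H\sigma$. This instance is lower by $(\star)$, which completes Case 2.

**Size of the derivation.** Apart from claims of lower instances, we have used Lemmas 7, 9, 11 and 15, the pigeonhole principle and elementary propositional reasoning. The loops and case distinctions are nested to constant depth, and each has small length. Every substituted matrix is built from $x$ by a bounded number of products, inverses, lifts, relabellings and sections. The bounds in Section 5 depend only on $n$ and not on the level. Hence a single small number $Q$ suffices. ∎

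## 8 Discussion and future work

Theorem 1 shows that non-isomorphism of graphs always has quasipolynomial proofs in textbook propositional logic. We have not optimised the exponent $c$. It would be interesting to match the running time $n^{O(\log n)}$ of [9], in Frege or in extended Frege. A polynomial bound for all graphs would put graph isomorphism in coNP. A more accessible question is whether graphs of bounded degree have Frege refutations of polynomial size.

Unbounded formula depth is necessary. Take two edgeless graphs with colour classes of sizes $(k+1,k)$ and $(k,k+1)$. Set the variables between different colours to false, and identify the second block of variables with the transpose of the first. Then $\mathrm{ISO}$ becomes the bijective pigeonhole principle. This requires size $2^{k^{\Omega(1)}}$ in Frege systems of any fixed depth [10, 16].

**Symmetry of the refutations.** The refutations in [15] respect the automorphisms of the two graphs. Ours need not, because they depend on choices of generators and coset representatives. We therefore obtain no upper bound for the symmetric systems of [7]. The question of [17] about resolution with local or dynamic symmetry rules also remains open.

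## References

[1] L. Babai. Graph isomorphism in quasipolynomial time. STOC 2016. Full version arXiv:1512.03547.

[2] L. Babai, E. M. Luks, Á. Seress. Permutation groups in NC. STOC 1987.

[3] C. Berkholz, M. Grohe. Limitations of algebraic approaches to graph isomorphism testing. ICALP 2015.

[4] S. R. Buss. Polynomial size proofs of the propositional pigeonhole principle. *J. Symbolic Logic* 52, 1987.

[5] P. J. Cameron. Finite permutation groups and finite simple groups. *Bull. London Math. Soc.* 13, 1981.

[6] S. A. Cook, R. A. Reckhow. The relative efficiency of propositional proof systems. *J. Symbolic Logic* 44, 1979.

[7] A. Dawar, E. Grädel, L. Kullmann, B. Pago. Symmetric proofs in the Ideal Proof System. arXiv:2504.16820, 2025.

[8] J. A. Grochow, T. Pitassi. Circuit complexity, proof complexity, and polynomial identity testing: the Ideal Proof System. *J. ACM* 65, 2018.

[9] M. Hajiaghayi, M. JafariRaviz. Deterministic $n^{O(\log n)}$ graph isomorphism algorithm via inherited decompositions. arXiv:2611.01399, 2026.

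[10] J. Krajíček, P. Pudlák, A. Woods. An exponential lower bound to the size of bounded depth Frege proofs of the pigeonhole principle. *Random Structures & Algorithms* 7, 1995.

[11] E. M. Luks. Isomorphism of graphs of bounded valence can be tested in polynomial time. *J. Comput. System Sci.* 25, 1982.

[12] A. Maróti. On the orders of primitive groups. *J. Algebra* 258, 2002.

[13] R. O'Donnell, J. Wright, C. Wu, Y. Zhou. Hardness of robust graph isomorphism, Lasserre gaps, and asymmetry of random graphs. SODA 2014.

[14] OpenAI. Choiceless polynomial time with counting does not capture polynomial time. Preprint, github.com/openai/math, 2026.

[15] B. Pago. Finite model theory and proof complexity revisited: Distinguishing graphs in Choiceless Polynomial Time and the extended polynomial calculus. CSL 2023. arXiv:2206.05086.

[16] T. Pitassi, P. Beame, R. Impagliazzo. Exponential lower bounds for the pigeonhole principle. *Comput. Complexity* 3, 1993.

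[17] P. Schweitzer, C. Seebach. Resolution with symmetry rule applied to linear equations. STACS 2021. arXiv:2101.05142.

[18] J. Torán. On the resolution complexity of graph non-isomorphism. SAT 2013.

[19] J. Torán, F. Wörz. Number of variables for graph differentiation and the resolution of graph isomorphism formulas. *ACM Trans. Comput. Log.* 24, 2023.

## Appendix

*Proof of Lemma 13.* Identify $\Delta$ with $[m]$. The case $m=1$ is trivial. We use the convention $(i\ i)=1$. The powers $a,a^2,\dots,a^m$ are small matrices of formulas. The pigeonhole principle and injectivity give a short proof that every point returns to itself within $m$ steps.

Let $a_i$ fix all points greater than $i$, and map each $u\le i$ to the first of $u^a,u^{a^2},\dots,u^{a^m}$ that lies in $[i]$. Each $a_i$ is defined directly from the powers of $a$, so it is a small matrix. We have $a_m=a$ and $a_1=1$.

**Part (1).** By downward induction on $i$, we derive that $a_i$ is a permutation and that
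$$a_i=a_{i-1}\,s_i(a),\qquad\text{where }s_i(a):=(i\ \ i^{a_i}).$$
For the step, let $u<i$ and distinguish cases according to the return times. If $u^{a_i}\ne i$, then $u^{a_{i-1}}=u^{a_i}$. If $u^{a_i}=i$, then $i^{a_i}\ne i$ by injectivity, and $i^{a_i}$ is the first point of $[i-1]$ visited after $u$. These two cases give the equation. It follows that $a=s_2(a)\cdots s_m(a)$.

**Part (2).** Let $\varepsilon_i(a)$ be the parity of the number of nontrivial letters among $s_2(a),\dots,s_i(a)$. Put $\mathrm{sgn}(a):=(-1)^{\varepsilon_m(a)}$. For a constant transposition $\tau$, let $\tau_i:=a_i^{-1}(a\tau)_i$. Then $\tau_m=\tau$, $\tau_1=1$, and
$$s_i(a)\,\tau_i=\tau_{i-1}\,s_i(a\tau).\tag{4}$$

We derive by downward induction that each $\tau_i$ is $1$ or a transposition. Distinguish cases according to $\tau_i$ and $q:=i^{a_i}$. By (4),
$$\tau_{i-1}=(i\ q)\,\tau_i\,(i\ \ q^{\tau_i}).$$
If $\tau_i$ fixes $i$, this equals $\tau_i$. If $\tau_i=(i\ p)$, it moves only points of $\{i,p,q\}$. It also fixes $i$, because $a_{i-1}$ and $(a\tau)_{i-1}$ do. So it is again $1$ or a transposition.

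Next use upward induction, with a case distinction on the four letters in (4). It shows that the parity of $\tau_i$ is $\varepsilon_i(a)+\varepsilon_i(a\tau)$. For $i=m$ this gives $\mathrm{sgn}(a\tau)=-\mathrm{sgn}(a)$. Writing a constant $g$ as a product of transpositions proves (2).

**Part (3).** For $g\in Z$ put $g_i:=a_i^{-1}(ag)_i$. Applying the preceding argument twice shows that $g_i$ is a product of at most two transpositions, with parity $\varepsilon_i(a)+\varepsilon_i(ag)$. We also have $s_i(a)\,g_i=g_{i-1}\,s_i(ag)$. With $\kappa:=(1\ 2)$, define
$$e_i(a):=\kappa^{\varepsilon_{i-1}(a)}\,s_i(a)\,\kappa^{\varepsilon_i(a)},\qquad r_i:=\kappa^{\varepsilon_i(a)}\,g_i\,\kappa^{\varepsilon_i(ag)}.$$
Both are products of an even number of transpositions, at most two and at most four respectively. So they are letters over $Z$ and $ZZ$. Moreover,
$$e_i(a)\,r_i=\kappa^{\varepsilon_{i-1}(a)}\,s_i(a)\,g_i\,\kappa^{\varepsilon_i(ag)}=\kappa^{\varepsilon_{i-1}(a)}\,g_{i-1}\,s_i(ag)\,\kappa^{\varepsilon_i(ag)}=r_{i-1}\,e_i(ag).$$
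Finally, $e_i(1)=1$ and $r_1=1$. If $\mathrm{sgn}(a)=1$, then $\varepsilon_m(a)=\varepsilon_m(ag)=0$, so $r_m=g$.

Each induction above has at most $m$ steps, and each step is a case distinction over $m^{O(1)}$ cases involving small formulas. All derivations are therefore short. ∎
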